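\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate,hyperref}
\usepackage{times}

\newcommand{\bbA}{{\mathbb{A}}}
\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\FF}{{\mathbb{F}}}
\newcommand{\KK}{{\mathbb{K}}}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\TT}{{\mathbb{T}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\Qb}{{\overline{\mathbb{Q}}_2}}

\newcommand{\bG}{{\mathbf{G}}}
\newcommand{\bH}{{\mathbf{H}}}
\newcommand{\bK}{{\mathbf{K}}}
\newcommand{\bM}{{\mathbf{M}}}
\newcommand{\bO}{{\mathbf{O}}}
\newcommand{\bT}{{\mathbf{T}}}
\newcommand{\bZ}{{\mathbf{Z}}}

\newcommand{\cE}{{\mathcal{E}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cU}{{\mathcal{U}}}
\newcommand{\cX}{{\mathcal{X}}}
\newcommand{\fm}{{\mathfrak{m}}}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Frob}{\operatorname{Frob}}
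\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Syl}{\operatorname{Syl}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\ad}{{\mathrm{ad}}}
\newcommand{\GL}{{\operatorname{GL}}}
\newcommand{\PGL}{{\operatorname{PGL}}}
\newcommand{\SL}{{\operatorname{SL}}}
\newcommand{\tw}[1]{{}^#1\!}
\newcommand{\ov}{\overline}
\def\cent#1#2{{\mathbf C}_{#1}(#2)}
\def\norm#1#2{{\mathbf N}_{#1}(#2)}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}

\numberwithin{equation}{section}

\begin{document}

\title[Principal $2$-blocks under coprime actions]
  {Principal $2$-blocks under coprime actions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\keywords{Coprime action, blocks, source algebras, automorphic forms}

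\subjclass[2020]{20C20, 20C33, 11F70}

\begin{abstract}
If a finite group $A$ acts coprimely on a finite group $G$ and centralizes a
Sylow $2$-subgroup, then the principal $2$-blocks of $G$ and of $\cent GA$ are
splendidly Morita equivalent, provided that $G$ induces no exceptional graph
automorphism on a composition factor $G_2(3^m)$. The equivalence is cut out by
Hecke operators on the projective line over a finite field.
\end{abstract}

\maketitle

\section{Introduction}

When a finite group $A$ acts on a finite group $G$ of coprime order, the
$A$-invariant part of the character theory of $G$ is mirrored in the fixed
point subgroup $C=\cent GA$. This is the content of the Glauberman--Isaacs
correspondence. One would like to know how much of this survives in
characteristic $p$. Malle, Navarro and Sp\"ath \cite{MNS} proved that invariant
$p$-blocks contain invariant characters. The conjecture from \cite{Nav94} that
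the invariant irreducible Brauer characters of $G$ are as numerous as the
irreducible Brauer characters of $C$ has led to much further work, see
\cite{SV,FW}.

Behind these numerical questions lies a structural one. Watanabe \cite{Wa}
showed that if $A$ is solvable and centralizes a defect group of an invariant
block, then this block is isotypic to a block of $C$. Are the two module
categories related as well? They are Morita equivalent if the defect group is
normal \cite{KM} or if $G$ is $p$-solvable \cite{HL}, and extensions of
nilpotent blocks are treated in \cite{PZ}. The main obstacle is formed by the
groups of Lie type, where $\bG(q^r)$ has to be compared with $\bG(q)$. Puig
\cite{Pu} described the source algebras when $p$ divides $q-1$ and does not
divide the order of the Weyl group. For $p=2$ there are results on Ree groups
\cite{KMN} and on groups of $2$-rank two (see for example \cite{KL}), but for
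the large exceptional groups even the decomposition numbers are unknown. The
recent work on Donovan's conjecture \cite{OAI} bounds the number of Morita
classes that can occur, without saying which blocks are equivalent.

We answer the question for principal $2$-blocks, up to one configuration. An
automorphism of $G_2(3^m)$ is an \emph{exceptional graph automorphism} if it is
not the product of an inner and a field automorphism. We shall assume:
\begin{equation}\tag{$*$}\label{star}
\begin{minipage}{0.86\textwidth}
No element of $G$ induces an exceptional graph automorphism on a simple direct
factor $G_2(3^m)$ of a chief factor of $G$.
\end{minipage}
\end{equation}

\begin{thm}\label{main}
Let $G$ be a finite group satisfying \eqref{star}, and let $A$ act on $G$ with
$(|A|,|G|)=1$. Suppose that $C=\cent GA$ contains a Sylow $2$-subgroup of $G$.
Then there is an idempotent $j\in\ZZ_2G$, centralized by $C$, such that
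$V\mapsto jV$ is a Morita equivalence from the principal block of $\ZZ_2G$ to
the principal block of $\ZZ_2C$. The equivalence is splendid, so the two blocks
have isomorphic source algebras.
\end{thm}

This gives a Glauberman correspondence for simple modules.

\begin{cor}\label{maincor}
In the situation of Theorem~\ref{main} there is a canonical bijection
$V\mapsto V^*$ from the simple modules in the principal $2$-block of $G$ to
those in the principal $2$-block of $C$, such that $V^*$ is a direct summand of
the restriction of $V$ to $C$. It preserves vertices, sources and extension
groups, and the two blocks have the same decomposition matrix.
\end{cor}

For groups of Lie type the proof gives more, and no type has to be excluded.

\begin{thm}\label{mainLie}
Let $\bG$ be a simple simply connected algebraic group defined over $\FF_q$,
with $q$ odd. Let $n$ be odd, and prime to $3$ if $\bG(q)=\tw3D_4(q)$. Then the
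principal blocks of $\ZZ_2\bG(q^n)$ and $\ZZ_2\bG(q)$ are splendidly Morita
equivalent.
\end{thm}

So, for instance, the source algebra of the principal $2$-block of $E_8(p_0^f)$
depends only on the odd prime $p_0$ and the $2$-part of $f$. The corresponding
statement for fusion systems is due to Broto, M{\o}ller and Oliver \cite{BMO}.

We should say where the results stop. Non-principal blocks and odd primes are
not treated. For odd $p$ the analogue of Theorem~\ref{main} is false in
general: the Brauer tree of the principal $5$-block of $\tw2B_2(8)$ is not a
star, while that of $\tw2B_2(2)$ is. Hypothesis \eqref{star} is forced on us by
the method, and we know of no example in which it is needed.

The idea of the proof is to regard the group algebra of $\bG(q^r)$, as a
bimodule for $\bG(q^r)$ and $\bG(q)$, as part of a space of automorphic forms
on $\PP^1$, with level structures at a point of degree $r$ and at infinity.
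Localizing at the Eisenstein ideal modulo $2$ selects a direct summand. The
Langlands parameters that remain have the same ramification at the two points,
and this makes the summand small enough to be invertible.

The paper is organized as follows. Section~\ref{sec_crit} contains a local
criterion for Morita equivalence. In Section~\ref{sec_hecke} we construct the
required idempotent by means of Hecke operators. Section~\ref{sec_qs} deals
with quasi-simple groups and their central products, and the reductions to
this case are carried out in the last section.

\section{A criterion for Morita equivalence}\label{sec_crit}

Let $\cO$ be the ring of integers of a finite extension of $\QQ_p$, with
residue field $k$. We write $B_0(G)$ for the principal block algebra of $\cO G$
and $\alpha$ for augmentation maps. Bimodules are viewed as modules for direct
products. For $p$-permutation modules, the Brauer construction and source
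algebras we refer to \cite{Li}.

If a group $N$ acts on $G$, then up to conjugacy $(\cO G)^N$ has a unique
primitive idempotent of augmentation $1$. We call it a \emph{principal
idempotent} of $(\cO G)^N$. It lies in $B_0(G)$ and stays primitive when $\cO$
is enlarged. Every idempotent of augmentation $1$ in $(\cO G)^N$ has a
principal idempotent as a summand. The same remarks apply over $k$.

\begin{lem}\label{lem_split}
Let $H\le G$ have index prime to $p$, and let $j$ be a principal idempotent of
$(\cO G)^H$. Then $\cO Gj\cO G=B_0(G)$, and the map $B_0(H)\to j\cO Gj$,
$y\mapsto yj$, is a split injection of $H\times H$-modules.
\end{lem}

\begin{proof}
The element $\Tr_H^G(j)$ of $\bZ(B_0(G))$ has augmentation $|G:H|$, so it is a
unit there. This gives the first claim.

Let $\pr:\cO G\to\cO H$ be the projection. Since $j$ is primitive, we have
$j\in B_0(H)j$, and so $z=\pr(j)$ lies in $\bZ(B_0(H))$. It suffices to show
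that $\alpha(z)$ is a unit. Let $P\in\Syl_p(H)$ and write
$\cent GP=\bZ(P)\times O$. By Brauer's third main theorem, $\Br_P(j)$ is a
non-zero idempotent in the principal block of $k\cent GP$, which is a local
algebra. Hence $\Br_P(j)=|O|^{-1}\sum_{g\in O}g$. As $\Br_P$ commutes with
$\pr$ and with augmentation, $\alpha(z)$ reduces to $|O:O\cap H|^{-1}\ne0$.
\end{proof}

In this situation we call $(G,H)$ a \emph{Morita pair} if $j\cO Gj=\cO Hj$.
Then $V\mapsto jV$ is a Morita equivalence from $B_0(G)$ to $B_0(H)$, by the
lemma. It is splendid: if $e\in(\cO H)^P$ is a source idempotent of $B_0(H)$,
then multiplication by $j$ is an isomorphism of interior $P$-algebras
$e\cO He\to ej\cO Gej$, and so $ej$ is a source idempotent of $B_0(G)$.

The notion does not depend on $\cO$, and it is enough to have $j\cO Gj=\cO Hj$
for some idempotent $j\in(\cO G)^H$ of augmentation $1$. It follows that Morita
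pairs pass to quotients, that normal $p'$-subgroups of $G$ may be factored out,
and that $(G,J)$ is a Morita pair if $(G,H)$ and $(H,J)$ are.

\begin{lem}\label{lem_odd}
Let $N$ act on $G$, and let $N_0$ be a normal subgroup of $N$ of index prime to
$p$. Then a principal idempotent of $(\cO G)^N$ is also a principal idempotent
of $(\cO G)^{N_0}$.
\end{lem}

\begin{proof}
Let $\ov\cE$ be the quotient of $\cE=(\cO G)^{N_0}$ by its radical. The
augmentation corresponds to a simple factor $k$ of $\ov\cE$, whose identity is
fixed by $N$. Since $\cE^N\to\ov\cE^N$ is surjective, this identity lifts to an
idempotent in $\cE^N$, which is primitive in $\cE$.
\end{proof}

Let $L\le K$ be finite groups and $Z_0\le\bZ(K)\cap L$ a $p$-subgroup. We say
that an idempotent $i\in(kK)^L$ of augmentation $1$ is \emph{reduced} for
$(L,Z_0)$ if no non-zero direct summand of the $L\times L$-module $ikKi$ is a
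projective module for $(L\times L)/\Delta Z_0$.

Recall that $H$ \emph{controls $p$-fusion} in $G$ if $p\nmid|G:H|$ and
$g\in\cent GQH$ whenever $Q$ and $Q^g$ are $p$-subgroups of $H$. Counting the
fixed points of $Q$ on the cosets of $H$ then shows that $|\cent GQ:\cent HQ|$
is prime to $p$. The following criterion is in the spirit of Brou\'e's gluing
of local equivalences \cite{Br} and of its version for Scott modules in
\cite{KL}.

\begin{prop}\label{prop_crit}
Let $H$ control $p$-fusion in $G$. Suppose that for every $p$-subgroup $Q$ of
$H$, including $Q=1$, one of the following holds for $K=\cent GQ$, $L=\cent HQ$
and $N=\norm HQ$:
\begin{enumerate}[\rm(i)]
\item $K=\bO_{p'}(K)L$,
\item $(kK)^N$ contains an idempotent which is reduced for $(L,\bZ(Q))$.
\end{enumerate}
Then $(G,H)$ is a Morita pair.
\end{prop}

\begin{proof}
Let $j$ be a principal idempotent of $(\cO G)^H$. By Lemma~\ref{lem_split} we
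have $\cE:=j\cO Gj=\cO Hj\oplus X$ for some $p$-permutation $H\times H$-module
$X$. Assume that $X\ne0$. By control of fusion, a $p$-subgroup of $H\times H$
that fixes an element of $G$ is conjugate to $\Delta Q$ for some $Q\le H$.
Choose $Q$ of maximal order with $X(\Delta Q)\ne0$. Then $X(\Delta Q)$ is
projective for $\norm{H\times H}{\Delta Q}/\Delta Q$, and hence for
$(L\times L)/\Delta\bZ(Q)$. With $f=\Br_Q(j)\in(kK)^N$ we have
\[ fkKf=kLf\oplus X(\Delta Q). \]

We claim that $f$ is primitive in $(kK)^N$. Let $f_1\in f(kK)^Nf$ be an
idempotent of augmentation $0$. If $Q<R\le N$ is a $p$-subgroup, then
$X(\Delta R)=0$, so the algebra $\cE(\Delta R)$ is isomorphic to the principal
block of $k\cent HR$. In this algebra $\Br_R(f_1)$ is a central idempotent of
augmentation $0$, whence $\Br_R(f_1)=0$. As this holds for all such $R$, we get
$f_1\in\Tr_Q^N(kK)=\Br_Q(\Tr_Q^H(\cO G))$. So $f_1=\Br_Q(y)$ for some $y$ in
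the local ring $\cE^H$. Since $\alpha(y)$ is not a unit, $y$ lies in the
radical, and $f_1=0$. This proves the claim.

Thus $f$ is a principal idempotent of $(kK)^N$. In case (i) the group
$\bO_{p'}(K)$ acts trivially on $f$, so $fkKf=kLf$. In case (ii), $f$ is
conjugate in $(kK)^N$ to a summand of a reduced idempotent $i$, so
$X(\Delta Q)$ is isomorphic to a direct summand of $ikKi$. In both cases
$X(\Delta Q)=0$, a contradiction.
\end{proof}

\section{Hecke operators on the projective line}\label{sec_hecke}

From now on $p=2$, and $\cO$ is large enough. Let $q$ be a power of an odd
prime $p_0$. Let $\bG$ be either $\GL_2$ or a simple simply connected group,
split over $\FF_{p_0}$ and pinned, with maximal torus $\bT$. Let $\gamma$ be an
automorphism of order $\delta$ preserving the pinning, with $\gamma=1$ for
$\GL_2$. We give $\bG$ the $\FF_q$-structure with Frobenius map $F=\gamma F_q$.
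For a prime $r\nmid2\delta$ we put
\[ G=\bG^F,\qquad G'=\bG^{F^r}, \]
and call $(G',G)$ a \emph{subfield pair}. The index $|G':G|$ is odd.

Fix $x\in\FF_{q^r}\setminus\FF_q$. Let $\Omega_0$ be the semidirect product of
$\bT_\ad^F$ with the direct product of the group of pinned automorphisms
commuting with $\gamma$ and of $\Gal(\FF_{q^{r\delta}}/\FF_{p_0}(x))$. It acts
on $G'$ and on $G$. Let $\Omega\le\Aut(G')$ be generated by the automorphisms
induced by $\Omega_0$ and by $G$. A group of automorphisms of $G'$ is
\emph{admissible} if it lies in $\Omega$ for some choice of $x$.

Let $u'$ and $u$ be the sums of the primitive central idempotents belonging to
the unipotent characters of $G'$ and of $G$, respectively. Their coefficients
need not lie in $\cO$. The aim of this section is the following result.

\begin{thm}\label{thm_idem}
A principal idempotent $i$ of $(\cO G')^\Omega$ satisfies $u'i=iu$. In
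particular, $u$ commutes with every element of $i\cO G'i$.
\end{thm}

Let $\KK=\FF_q(t)$, with ring of adeles $\bbA$. For a place $v$ let $O_v$ be
the completed local ring, $k_v$ its residue field and $I_v$ the inertia group.
We also write $x$ for the place of degree $r$ given by $t\mapsto x$. We fix an
isomorphism $\Qb\cong\CC$ and use the finite form
${}^L\bG=\widehat\bG\rtimes\langle\gamma\rangle$ of the $L$-group. Here is the
input from the Langlands correspondence. Part (a) is due to V.~Lafforgue
\cite[Thm.~12.3]{Laf}. Part (b) combines the local-global compatibility of
Genestier and Lafforgue \cite{GL} with Eteve's theorem \cite{Et} that in depth
zero their parameter is tame and is given on inertia by the semisimple label of
the Lusztig series.

\begin{thm}\label{thm_Laf}
Let $\bM$ be a connected reductive group over $\FF_q$, and let $\tau$ be an
irreducible cuspidal automorphic representation of $\bM(\bbA)$ whose central
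character has finite order. Then there is a continuous $L$-homomorphism
$\sigma$ from the absolute Galois group of $\KK$ to ${}^L\bM(\Qb)$, defined
over a finite extension of $\QQ_2$, with the following properties.
\begin{enumerate}[\rm(a)]
\item If $\tau_v$ has a non-zero vector fixed by $\bM(O_v)$, then $\sigma$ is
 unramified at $v$, and the semisimple part of $\sigma(\Frob_v)$ is the Satake
 parameter of $\tau_v$.
\item Suppose that the restriction of $\tau_v$ to $\bM(O_v)$ contains the
 inflation of an irreducible character $\psi$ of $\bM(k_v)$. Then $\sigma(I_v)$
 consists of unipotent elements if and only if $\psi$ is unipotent.
\end{enumerate}
\end{thm}

Let $\cU=\prod_v\cU_v$, where $\cU_v=\bG(O_v)$ for $v\ne x,\infty$, and $\cU_v$
is the kernel of $\bG(O_v)\to\bG(k_v)$ for $v=x,\infty$. Put
\[ \cX=\bG(\KK)\backslash\bG(\bbA)/\cU. \]
The group $\bG(k_x)\times\bG(k_\infty)=G'\times G$ acts on $\cX$. So does
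$\Omega_0$, where field automorphisms act on constants and fix $t$. Thus the
free $\cO$-module $\cO\cX$ is a permutation module for
$\Gamma=(G'\times G)\rtimes\Omega_0$.

Let $\Lambda$ be the set of $\gamma$-fixed dominant cocharacters of $\bT$. For
$\lambda\in\Lambda$ let $\xi_\lambda\in\cX$ be the class of the adele with
component $\lambda(t)$ at the place $0$ and $1$ elsewhere. By the
classification of $\bG$-bundles on $\PP^1$ (see \cite{Gi}), the $\xi_\lambda$
are representatives of the $G'\times G$-orbits $\cX_\lambda$ on $\cX$, and the
stabilizer of $\xi_\lambda$ in $G'\times G$ is the semidirect product of a
$p_0$-group with the diagonal copy of $\cent G\lambda$. In particular
$\cO\cX_0\cong\cO G'$ as $\Gamma$-modules, with $\xi_0\mapsto1$.

For $v\ne x,\infty$ let $\TT_v$ be the spherical Hecke algebra at $v$ over
$\cO$. By the Satake isomorphism it is a finitely generated commutative
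$\cO$-algebra. The algebra $\TT=\bigotimes_{v\ne x,\infty}\TT_v$ acts on
$\cO\cX$. It commutes with $G'\times G$ and is normalized by $\Omega_0$. We
have $\alpha(T\xi)=\deg(T)\alpha(\xi)$, where $\deg:\TT\to\cO$ is the character
by which $\TT$ acts on the trivial representation. Let $\fm$ be the maximal
ideal of all $T$ for which $\deg(T)$ is not a unit.

\begin{lem}\label{lem_X}
\begin{enumerate}[\rm(a)]
\item The $\TT_0$-module $\cO\cX$ is finitely generated.
\item There is a homomorphism of $\Gamma$-modules $\beta:\cO\cX\to\cO G'$ which
 preserves augmentation.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $\lambda,\mu\in\Lambda$ be such that every simple root orthogonal to
$\lambda$ is orthogonal to $\mu$, and let $T_\mu\in\TT_0$ be the double coset
of $\mu(t)$. We claim that
\begin{equation}\label{eq_tri}
 T_\mu\xi_\lambda\in\xi_{\lambda+\mu}+\sum_{\nu<\lambda+\mu}\cO\cX_\nu .
\end{equation}
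We use standard facts on the affine Grassmannian at $0$, see
\cite[\S2.1, \S2.3]{Zhu}. The element $T_\mu\xi_\lambda$ is the sum over the
points $y$ in relative position $\mu$ to $\lambda(t)$. Such a point lies in the
closure of the Schubert cell of $\lambda+\mu$, so it defines a bundle of type
$\nu\le\lambda+\mu$. If equality holds, then $y=g\cdot(\lambda+\mu)(t)$ for a
constant element $g\in\bG$. Since convolution is bijective over the open cell,
$g$ fixes the point $\lambda(t)$. By our assumption the points $\lambda(t)$ and
$(\lambda+\mu)(t)$ have the same stabilizer in $\bG$, so $y=(\lambda+\mu)(t)$.
This proves \eqref{eq_tri}.

For a set $J$ of simple roots, the elements of $\Lambda$ orthogonal to exactly
the simple roots in $J$ form an ideal in the finitely generated monoid of all
elements of $\Lambda$ orthogonal to $J$. This ideal has finitely many
generators. By \eqref{eq_tri} and induction on the dominance order, the orbits
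$\cX_\lambda$ of all these generators generate $\cO\cX$.

(b) Let $\Gamma_\lambda$ be the stabilizer of $\xi_\lambda$ in $\Gamma$. Since
$\Omega_0$ permutes the $\xi_\lambda$, the group $\Gamma_\lambda$ is the
product of the stabilizers in $G'\times G$ and in $\Omega_0$. Hence
$\Gamma_\lambda\cap\Gamma_0$ has odd index in $\Gamma_\lambda$. For one
$\xi_\lambda$ in each $\Gamma$-orbit, define $\beta(\xi_\lambda)\in\cO\cX_0$ to
be the average over the $\Gamma_\lambda$-orbit of $\xi_0$.
\end{proof}

Let $\Pi$ be the fundamental group of $\PP^1_{\FF_q}\setminus\{x,\infty\}$. The
next lemma is the reason why the method works.

\begin{lem}\label{lem_Gal}
Let $\rho:\Pi\to D$ be a continuous surjection onto a profinite group of order
prime to $r$. Suppose that the image $D_0$ of the geometric fundamental group
is a pro-$2$ group. Then $\rho(I_x)=D_0=\rho(I_\infty)$.
\end{lem}

\begin{proof}
As $q$ is odd, $\rho$ is tamely ramified. So $D_0$ is topologically generated
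by elements $\tau_1,\ldots,\tau_r,\tau_\infty$ with product $1$, where
$\tau_\infty$ generates a conjugate of $\rho(I_\infty)$ and each other $\tau_i$
generates a conjugate of $\rho(I_x)$. Let $D_x$ be the image of the
decomposition group at $x$. Then $D_xD_0$ is a normal subgroup of $D$ of index
dividing $r$, so it equals $D$. Since $D_x$ normalizes $\rho(I_x)$, all
conjugates of $\rho(I_x)$ are conjugate under $D_0$. Therefore
$\tau_1,\ldots,\tau_r$ have the same image $\ov\tau$ in the Frattini quotient
of $D_0$, and $\ov\tau$ generates this quotient. As $r$ is odd, $\tau_\infty$
maps to $\ov\tau$ as well. So each of these elements generates $D_0$.
\end{proof}

\begin{prop}\label{prop_aut}
Let $\pi$ be an irreducible automorphic representation of $\bG(\bbA)$ with
$\pi^\cU\ne0$. Suppose that $\TT$ acts on $\pi^\cU$ by a character with
integral values which is congruent to $\deg$. If $\chi'\otimes\chi$ is an
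irreducible constituent of the $G'\times G$-module $\pi^\cU$, then $\chi'$ is
unipotent if and only if $\chi$ is unipotent.
\end{prop}

\begin{proof}
By \cite[Prop.~2]{Lan}, $\pi$ is a constituent of a representation
parabolically induced from a cuspidal representation of $\bM(\bbA)$, for some
standard Levi subgroup $\bM$. The latter is the twist of a representation
$\tau$ as in Theorem~\ref{thm_Laf} by an unramified character, which
corresponds to a $\gamma$-fixed central element $z$ of $\widehat\bM$. Let
$\sigma$ be a parameter for $\tau$. It factors through $\Pi$. For $w$ in the
Weil group put
\[ \rho(w)=\sigma(w)z^{\deg w}\in{}^L\bG(\Qb). \]
For $v\ne x,\infty$, the semisimple part of $\rho(\Frob_v)$ is the Satake
parameter of $\pi_v$.

Embed ${}^L\bG$ in some $\GL_d$. The coefficients of the characteristic
polynomial of a Satake parameter at $v$ are the eigenvalues of certain elements
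of $\TT_v$. So the characteristic polynomial of $\rho(\Frob_v)$ is integral and
congruent to the one for the trivial representation. The Satake parameter of
the trivial representation is the product of $\gamma^{\deg v}$ with a commuting
element whose eigenvalues are powers of $q^{1/2}$, and these are congruent to
$1$. Hence $\rho(\Frob_v)$ and $\gamma^{\deg v}$ have congruent characteristic
polynomials.

Taking $v=0$ we see that the eigenvalues of $z$ are units. So $\rho$ extends
continuously to $\Pi$, and its image stabilizes a lattice. By Chebotarev's
theorem, every element of $\Pi$ of degree divisible by $\delta$ acts
unipotently on the reduction of this lattice. These elements form a normal
subgroup of index $\delta$, whose image under $\rho$ is therefore a pro-$2$
group. Now Lemma~\ref{lem_Gal} gives $\sigma(I_x)=\sigma(I_\infty)$.

By the Iwasawa decomposition, $\chi'$ is a constituent of the Harish-Chandra
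induction of an irreducible character $\psi'$ of $\bM(k_x)$ whose inflation
occurs in $\tau_x$. Moreover $\chi'$ is unipotent if and only if $\psi'$ is. By
Theorem~\ref{thm_Laf}(b) this happens if and only if $\sigma(I_x)$ is
unipotent. The same applies to $\chi$ and $I_\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_idem}]
Let $\epsilon=u'\otimes(1-u)+(1-u')\otimes u$. This is an $\Omega_0$-invariant
central idempotent in the group algebra of $G'\times G$ over the fraction field
of $\cO$. Consider the torsion-free $\TT$-module $V=\epsilon\,\cO\cX$. We claim
that its annihilator $I$ is not contained in $\fm$.

By Lemma~\ref{lem_X}(a), $V$ is finitely generated over $\TT_0$. So $\TT/I$ is
a finitely generated flat $\cO$-algebra. If $I\subseteq\fm$, then the closed
point $\fm$ lifts to a character $\eta$ of $\TT/I$ with values in a finite
extension of $\cO$, congruent to $\deg$. By Nakayama's lemma
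$V\otimes_{\TT,\eta}\Qb\ne0$. So there is a non-zero function $f$ on $\cX$
which factors through $\epsilon$ and is a Hecke eigenfunction with character
$\eta$. It generates an admissible representation at the place $0$, so it is an
automorphic form \cite[\S5]{BJ}. Let $\pi$ be an irreducible quotient of the
representation of $\bG(\bbA)$ generated by $f$. The image of $f$ in $\pi^\cU$
is non-zero. Hence $\TT$ acts on $\pi^\cU$ by $\eta$, and $\pi^\cU$ has a
constituent $\chi'\otimes\chi$ in which exactly one factor is unipotent. This
contradicts Proposition~\ref{prop_aut} and proves the claim.

Choose $T\in I\setminus\fm$. Replacing $T$ by the product of its
$\Omega_0$-conjugates, we may assume that it is $\Omega_0$-invariant. Then
$y=\beta(T\xi_0)\in\cO G'$ is fixed by the stabilizer of $\xi_0$, that is,
$y\in(\cO G')^\Omega$. Its augmentation $\deg(T)$ is a unit, and it is
annihilated by $\epsilon$. The last property means that $u'y=u'yu=yu$.

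The elements $u'$ and $u$ commute with $(\cO G')^\Omega$. So the solutions of
$u'y=yu$ form an ideal of this ring. The ideal contains $iyi$, which is a unit
of the local ring $i(\cO G')^\Omega i$, and hence it contains $i$. Finally, for
$w\in i\cO G'i$ we get $uw=u'w=wu'=wu$.
\end{proof}

\section{Quasi-simple groups and their central products}\label{sec_qs}

Apart from subfield pairs we need to consider \emph{Ree pairs}
$(G',G)=(\tw2G_2(q^r),\tw2G_2(q))$, where $q\ge3$ and $r$ is an odd prime. For
these we let $\Omega$ be generated by $G$ and the field automorphisms, and call
its subgroups admissible.

\begin{thm}\label{thm_qs}
Let $(G',G)$ be a subfield pair with $\bG$ simple, or a Ree pair. Let $i$ be a
principal idempotent of $(\cO G')^\Omega$. Let $S=G'/\bZ(G')$, and write
$\ov G$ and $\ov i$ for the images of $G$ in $S$ and of $i$ in $\cO S$. Then the
$\ov G\times\ov G$-module $\ov i\cO S\ov i$ has no non-zero projective summand.
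\end{thm}

Projective summands lift from $k$ to $\cO$, so the same then holds over $k$. In
most cases the theorem will follow from Theorem~\ref{thm_idem} and the next
lemma.

\begin{lem}\label{lem_pim}
Let $\bG$ be simple, $G=\bG^F$ and $Z=\bZ(G)$, and exclude $G=\SL_2(q)$ with
$q\equiv3\pmod4$. Then every projective indecomposable character $\Phi$ in the
principal $2$-block of $G/Z$ has a unipotent and a non-unipotent constituent.
\end{lem}

\begin{proof}
Let $\widehat\Phi$ be the projective indecomposable character of $G$ belonging
to the same simple module. By a theorem of Brou\'e and Michel
\cite[Thm.~9.12]{CE}, its constituents lie in Lusztig series of $2$-elements.
The regular character is uniform, so $\widehat\Phi$ has non-zero scalar product
with some Deligne--Lusztig character $R_T^G(\vartheta)$, where $\vartheta$ has
$2$-power order. Since $R_T^G(\vartheta)$ and $R_T^G(1)$ agree on $2$-regular
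elements, $\widehat\Phi$ has a unipotent constituent. This is trivial on $Z$,
so it also occurs in $\Phi$.

Assume now that all constituents of $\Phi$ are unipotent. Let $\bM$ be an
$F$-stable standard Levi subgroup which is minimal such that the Harish-Chandra
restriction $\Psi$ of $\Phi$ to $M=\bM^F$ is non-zero. Then $\Psi$ is a
projective character of $M/Z$, and its constituents are cuspidal unipotent.

If $\bM=\bT$, then $\Psi$ is a multiple of the trivial character, so
$|\bT^F/Z|$ is odd. But $|\bT^F|=\prod(q^d-1)$, where $d$ runs over the lengths
of the $\gamma$-orbits on the simple roots. Comparing with $|Z|$ we are left
with the excluded group. So $\bM\ne\bT$, and by Lusztig's classification of
cuspidal unipotent characters \cite[\S13.7]{Ca} the derived subgroup of $\bM$
is simple.

We make the following observation. Suppose that $\Psi$ has only one irreducible
constituent, or only two which are complex conjugate. Unipotent characters are
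rational on semisimple elements. So then each constituent vanishes on the
non-trivial $2$-elements of $M/Z$, and hence is of $2$-defect zero in $M/Z$.

If $M$ is of classical type, it has just one cuspidal unipotent character. This
lies in the principal $2$-block by \cite[Thm.~21.14]{CE}, contrary to the
observation.

If $M$ is of untwisted type $E_6$ or $E_7$, it has two cuspidal unipotent
characters and these are complex conjugate. So the observation applies. This
rules out $M=G$. It also rules out $G=E_8(q)$, since there $Z=1$, while
$\bZ(M)$ has even order and lies in the kernel of $\Psi$. There remains
$G=E_7(q)$ with $M$ of type $E_6$. But the Harish-Chandra series above
$E_6[\theta^{\pm1}]$ lie in non-principal $2$-blocks of $E_7(q)$, by \cite{En}.

Finally let $M=G$ be of type $G_2$, $\tw3D_4$, $F_4$, $\tw2E_6$ or $E_8$. Here
$|Z|$ is odd. If a maximal torus $T$ of $G$ has even order and $\vartheta$ is a
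character of $T$ of order $2$, then
$\langle\Phi,R_T^G(1)\rangle=\langle\Phi,R_T^G(\vartheta)\rangle=0$. This
applies to all tori whose order polynomial is divisible by $X+1$. Let
$D_\chi\in\QQ[X]$ be the degree polynomial of a unipotent character $\chi$. It
is computed from the uniform projection of $\chi$. Hence
$\sum_\chi\langle\Phi,\chi\rangle D_\chi$ is divisible by $(X+1)^e$, the full
power of $X+1$ in the order polynomial of $G$.

For cuspidal $\chi$, the polynomial $D_\chi$ is the product of a positive
constant, of $X^a(X-1)^b$ with $a$ and $b$ independent of $\chi$, and of
cyclotomic polynomials other than $X-1$, see \cite[\S13.9]{Ca}. So all these
$D_\chi$ have the same sign on the interval $(-1,0)$. It follows that
$(X+1)^e$ divides $D_\chi$ for each constituent $\chi$ of $\Phi$. By the same
tables, the cuspidal unipotent characters with this property are
\[ G_2[\theta^{\pm1}],\quad F_4[\theta^{\pm1}],\quad \tw2E_6[\theta^{\pm1}],
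   \quad E_8[\zeta^l]\ \ (1\le l\le4), \]
which have $2$-defect zero, and the complex conjugate pairs
$F_4[\pm\mathrm{i}]$ and $E_8[\pm\mathrm{i}]$. As $\Phi$ lies in the principal
block, only such a pair can occur in it. This again contradicts the
observation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_qs}]
First suppose that Lemma~\ref{lem_pim} applies to $G$. The image $\ov u$ of $u$
is the idempotent of the unipotent characters of $\ov G$. By
Theorem~\ref{thm_idem} it commutes with $\ov i\cO S\ov i$. An indecomposable
projective summand has the form $P_1\otimes P_2^*$, with $P_1$ and $P_2$
projective indecomposable in $B_0(\ov G)$. We obtain
$\ov uP_1\otimes((1-\ov u)P_2)^*=0$, contrary to the lemma.

In the two remaining cases we show that $i\cO G'i=\cO Gi$. Then
$\ov i\cO S\ov i\cong B_0(\ov G)$ by Lemma~\ref{lem_split}, and this bimodule
is indecomposable and not projective.

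Let $G=\SL_2(q)$ with $q\equiv3\pmod4$. Let $H\le\GL_2(q)$ and
$H'\le\GL_2(q^r)$ be the groups of matrices of determinant $\pm1$. They are
direct factors with central complements of odd order. By the Noether--Deuring
theorem $H$ controls $2$-fusion in $H'$. We check the hypothesis of
Proposition~\ref{prop_crit}. If $Q$ is not central, then its centralizer is
abelian and (i) holds. For central $Q$ we take the idempotent of
Theorem~\ref{thm_idem} for $\GL_2$ and project it to $kH'$. If it were not
reduced, then passing to coinvariants under the centres would give a projective
summand for $\PGL_2(q)\times\PGL_2(q)$. But each projective indecomposable
character in the principal block of $\PGL_2(q)$ has a unipotent constituent, as
in Lemma~\ref{lem_pim}. It also has a non-unipotent one, since it is fixed by
multiplication with the linear character of order $2$. This gives a
contradiction as before. So $(H',H)$ is a Morita pair.

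The group $H$ induces a normal subgroup of odd index in $\Omega$. By
Lemma~\ref{lem_odd}, $i$ is primitive in $(\cO G')^H$. The algebra
$(i\cO H'i)^H$ is graded by $H'/G'$, and its identity component is local with
residue field $k$. As $H'/G'$ is a $2$-group, the whole algebra is local, as in
Green's indecomposability theorem. Hence $i\cO H'i=\cO Hi$. Comparing identity
components gives $i\cO G'i=\cO Gi$.

Now let $(G',G)$ be a Ree pair. Again $i$ is primitive in $(\cO G')^G$, by
Lemma~\ref{lem_odd}. Let $R=\tw2G_2(3)\le G$ and $P\in\Syl_2(R)$. By a theorem
of Landrock, Michler and Okuyama (see \cite[Thm.~1.6]{KMN}), the blocks
$B_0(G)$ and $B_0(R)$ are splendidly Morita equivalent. The automizer $7{:}3$
of $P$ is self-normalizing in $\Aut(P)=\GL_3(2)$, so we may assume that the
bimodule has vertex $\Delta P$. The trivial $kG$-module corresponds to a simple
$kR$-module with trivial source and vertex $P$, which has odd dimension. The
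simple modules in the principal block of $R\cong\SL_2(8).3$ have dimensions
$1,1,1,6,12$. After twisting with a linear character of $R$ we may thus assume
that trivial modules correspond. The same holds for $G'$. Composing, we get a
Morita equivalence between $B_0(G')$ and $B_0(G)$ whose bimodule has trivial
source, vertex $\Delta P$ and a trivial quotient. So it is the Scott module
with vertex $\Delta P$, which is $\cO G'i$. Taking endomorphism rings over $G'$
we find $i\cO G'i=\cO Gi$.
\end{proof}

We now pass to central products.

\begin{cor}\label{cor_prod}
Let $L\le K$ be finite groups and $Z_0\le\bZ(K)\cap L$ a $2$-subgroup. Let $N$
act on $K$, stabilizing $L$ and inducing all conjugations by elements of $L$.
Suppose that $K=EL$, where $E=E_1\cdots E_s\ne1$ is a normal subgroup of $K$
and a central product of quasi-simple groups, such that:
\begin{enumerate}[\rm(1)]
\item $E_\nu$ is a quotient of $G_\nu'$ for a pair $(G_\nu',G_\nu)$ as in
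 Theorem~\ref{thm_qs}, and the image $L_\nu$ of $G_\nu$ lies in $L$;
\item $N$ permutes the pairs $(E_\nu,L_\nu)$, and the stabilizer of $E_\nu$
 acts on it through an admissible group.
\end{enumerate}
Then $(kK)^N$ contains an idempotent which is reduced for $(L,Z_0)$.
\end{cor}

\begin{proof}
For one $\nu$ in each $N$-orbit let $i_\nu\in kE_\nu$ be the image of the
idempotent of Theorem~\ref{thm_qs}. It is fixed by the stabilizer of $E_\nu$,
so we can define the other $i_\nu$ by transport with $N$. Then
$i=i_1\cdots i_s$ is an $N$-fixed idempotent of augmentation $1$, and
$\bO_{2'}(\bZ(E))$ acts trivially on it.

Let $L_0=L_1\cdots L_s$ and $Z\in\Syl_2(\bZ(E))$. Then
$Z_0\cap L_0\le Z\le L_0$. We have $ikKi=\bigoplus_y(ikEi)y$, where $y\in L$
runs over coset representatives for $E$ in $K$. Suppose that $ikKi$ has a
non-zero summand which is projective for $(L\times L)/\Delta Z_0$. Restrict it
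to $L_0\times L_0$ and take coinvariants under the $2$-group $Z\times Z$. The
result is a non-zero projective module for $L_0/Z\times L_0/Z$. It is a summand
of a direct sum of modules obtained from
$\bigotimes_\nu\ov i_\nu kS_\nu\ov i_\nu$ by twisting with automorphisms, where
$S_\nu=E_\nu/\bZ(E_\nu)$. By the Krull--Schmidt theorem this tensor product has
a projective summand. Restricting to the first factor we see that
$\ov i_1kS_1\ov i_1$ has one too, contrary to Theorem~\ref{thm_qs}.
\end{proof}

\section{Reduction}\label{sec_red}

We begin with the structure of a group in which a coprime automorphism
centralizes a Sylow $2$-subgroup. This is where the classification of finite
simple groups is used.

\begin{lem}\label{lem_struct}
Let $A$ be a group of prime order $r$ acting on $K$, with $r\nmid|K|$. Assume
that $\bO_{2'}(K)=1$ and that $L=\cent KA$ has odd index.
\begin{enumerate}[\rm(a)]
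\item The group $E=[K,A]$ is the product of the components $E_\nu$ of $K$ which
 are not centralized by $A$, and $K=EL$.
\item Each $E_\nu$ is $A$-invariant. It is a quotient of $G_\nu'$ for a pair
 $(G_\nu',G_\nu)$ as in Theorem~\ref{thm_qs}, and $\cent{E_\nu}A$ is the image
 of $G_\nu$.
\item An $r'$-group of automorphisms of $E_\nu$ which commutes with $A$ and
 contains no exceptional graph automorphism is admissible.
\end{enumerate}
\end{lem}

\begin{proof}
As $A$ centralizes a Sylow $2$-subgroup, it centralizes $\bO_2(K)$ and
normalizes each component. Suppose that $A$ acts non-trivially on a component
with simple quotient $S$. Then $S$ is of Lie type and $A$ acts by field
automorphisms, up to conjugacy in $\Aut(S)$; see \cite[\S2]{MNS} and
\cite[\S2.5]{GLS}. The characteristic is odd, since in characteristic $2$ the
fixed points have even index. The field has at least $27$ elements, so the
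Schur multiplier is not exceptional. As fixed points of coprime actions cover
the fixed points on quotients, this gives (b).

Every prime not exceeding the order of the group of outer diagonal
automorphisms of $S$ divides $|S|$. It follows from \cite[Thm.~2.5.12]{GLS}
that $\Out(S)$ has a normal Sylow $r$-subgroup. So the normal closure of $A$ in
$KA$ centralizes $\bO_2(K)$, normalizes all components, and induces an
$r$-group of outer automorphisms on each of them. Its $r'$-subgroup $[K,A]$
therefore induces inner automorphisms on the layer, and so lies in the
generalized Fitting subgroup $\mathbf F^*(K)$. Now
$[K,A]=[K,A,A]=[\mathbf F^*(K),A]$, which gives (a).

For (c), the case of Ree groups is clear. Otherwise, the automorphisms in
question are products of elements of $\bG_\ad^F$, pinned graph automorphisms
commuting with $F$, and field automorphisms of order prime to $r$. If $q=p_0^m$
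and $r^l$ is the $r$-part of $m$, then such field automorphisms fix the
subfield with $p_0^{r^{l+1}}$ elements. This subfield contains an element
$x\notin\FF_q$.
\end{proof}

We also use the following well-known consequence of Steinberg's results on
semisimple automorphisms \cite{St}. If a finite $2$-group $Q$ acts on a
connected reductive group $\bH$ in odd characteristic, then $\cent\bH Q^\circ$
is reductive and $\cent\bH Q/\cent\bH Q^\circ$ is a $2$-group.

\begin{proof}[Proof of Theorem~\ref{main}]
We show that $(G,C)$ is a Morita pair and that $C$ satisfies \eqref{star}. We
may assume that $|G|$ is even, so that $A$ is solvable by the odd order
theorem. If $A_0$ is a normal subgroup of prime index in $A$, then $A/A_0$ acts
on $\cent G{A_0}$ with fixed points $C$. By induction on $|A|$ and
transitivity, we may assume that $A$ has prime order $r$. We may also assume
that $\bO_{2'}(G)=1$.

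Let $E=[G,A]$. By Lemma~\ref{lem_struct} we have $C/(C\cap E)\cong G/E$, and
$C\cap E$ is the product of the images of the groups $G_\nu$. An element of $C$
that induces an exceptional graph automorphism on some $G_\nu$ also does so on
$G_\nu'$. Hence $C$ satisfies \eqref{star}.

If $Q$ and $Q^g$ are $2$-subgroups of $C$, then the coset $\cent GQg$ is
$A$-invariant. It meets $C$ by Glauberman's lemma \cite[(13.8)]{Isa}. So $C$
controls $2$-fusion in $G$, and it remains to verify the hypothesis of
Proposition~\ref{prop_crit}. Let $Q\le C$ be a $2$-subgroup, $K=\cent GQ$,
$L=\cent CQ$ and $N=\norm CQ$. Then $L=\cent KA$ has odd index in $K$. Let
$\ov K=K/\bO_{2'}(K)$. If $A$ centralizes $\ov K$, then (i) holds. So assume
that $[\ov K,A]\ne1$.

We claim that $N$ induces no exceptional graph automorphism on a component of
$[\ov K,A]$. Since $[K,A]\le\cent EQ$, it suffices to prove this for the simple
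factors of the non-abelian chief factors of $\cent EQN$ below $\cent EQ$. These
do not change if we replace $E$ by its covering group $\prod_\nu G_\nu'$. Ree
groups contribute no factor of type $G_2$, as their Sylow $2$-subgroups are
abelian. For each odd prime $p_0$, the product of the other $G_\nu'$ of
characteristic $p_0$ is the group of $\FF_{p_0}$-points of a semisimple group
$\bH$, which is a product of restrictions of scalars. Inner, diagonal, field
and pinned graph automorphisms of the $G_\nu'$ come from automorphisms of the
algebraic group $\bH$. So by \eqref{star} the group $C$ acts algebraically on
$\bH$. The non-abelian composition factors of $\cent\bH Q(\FF_{p_0})$ come from
the simple factors of the reductive group $\cent\bH Q^\circ$. On these $N$ acts
by algebraic automorphisms, which preserve root lengths. This proves the claim.

Now Lemma~\ref{lem_struct} shows that Corollary~\ref{cor_prod} applies to
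$\ov K$, the images of $L$ and $\bZ(Q)$, and $N$. So $(k\ov K)^N$ contains a
reduced idempotent. As $k\ov K$ is a direct factor of $kK$ and $\bO_{2'}(K)$
has odd order, this gives a reduced idempotent in $(kK)^N$. Thus (ii) holds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
Put $V^*=jV$, where $j$ is a principal idempotent of $(\ZZ_2G)^C$. This is a
direct summand of the restriction of $V$ to $C$. Its isomorphism class does not
depend on $j$, since any two choices are conjugate by a unit centralizing $C$.
The remaining assertions hold for every splendid Morita equivalence, see
\cite{Li}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainLie}]
By transitivity we may assume that $n=r$ is prime, so that
$(G',G)=(\bG(q^r),\bG(q))$ is a subfield pair. As $q$ and $q^r$ generate the
same closed subgroup of $\ZZ_2^\times$, the $2$-fusion systems of $G$ and $G'$
are isomorphic by \cite[Thm.~A]{BMO}. One is contained in the other, so they
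are equal, and $G$ controls $2$-fusion in $G'$. We again verify the hypothesis
of Proposition~\ref{prop_crit}.

Let $Q\le G$ be a $2$-subgroup, $\bK=\cent\bG Q$, $K=\bK(q^r)$, $L=\bK(q)$ and
$N=\norm GQ$. The index $|K:L|$ is odd, and $K_0=\bK^\circ(q^r)$ is a normal
subgroup of $2$-power index in $K$. If $\bK^\circ$ is a torus, then $K$ has a
normal $2$-complement and (i) holds.

Otherwise, the simply connected cover of $[\bK^\circ,\bK^\circ]$ is a product
of restrictions of scalars of simple groups $\bG_\nu$ over fields
$\FF_{q_\nu}$. Each of these contributes a factor to the odd number
$|K_0:K_0\cap L|$. Hence $r$ does not divide $[\FF_{q_\nu}:\FF_q]$, and
$\bG_\nu(q_\nu)$ is not of type $\tw3D_4$ if $r=3$. So
$(\bG_\nu(q_\nu^r),\bG_\nu(q_\nu))$ is a subfield pair. Let $E$ be the image of
$\prod_\nu\bG_\nu(q_\nu^r)$ in $K$. It is normal in $K$, and $K_0/E$ is
abelian. The group $N$ acts on $\bK$ by automorphisms defined over $\FF_q$. So
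the stabilizer of a factor acts on $\bG_\nu(q_\nu^r)$ by products of elements
of $\bG_{\nu,\ad}(q_\nu)$, pinned graph automorphisms, and field automorphisms
that fix $\FF_{q^r}$ elementwise. This action is admissible, with any
$x\in\FF_{q^r}\setminus\FF_q$. By Corollary~\ref{cor_prod}, $(k[EL])^N$
contains a reduced idempotent $i$. We may take it in the principal block.

It remains to pass from $EL$ to $K$. Let $P\in\Syl_2(E)$ be contained in $L$.
The Frattini argument and control of fusion give $K=E\cent KPL$. Let
$K_1/E=\bO_{2'}(K_0/E)$ and $K_2=E\cent{K_1}P$. Then $E\cent KP/K_2$ is a
normal $2$-subgroup of $K/K_2$. As $L$ has odd index, we get $K=K_2L$. By
Alperin's theorem on isomorphic blocks \cite{Al}, the natural map
$B_0(E)\to B_0(K_2)$ is an isomorphism. So $B_0(K)=\cO[EL]b$, where $b$ is the
identity of $B_0(K)$. By Lemma~\ref{lem_split}, multiplication by $b$ is then
an isomorphism $B_0(EL)\to B_0(K)$. Hence $ib$ is a reduced idempotent in
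$(kK)^N$, and (ii) holds.
\end{proof}

\end{document}
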